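\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F_2}
\newcommand{\MinVol}{\operatorname{MinVol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[Alexander polynomials of collapsing four-manifolds]
{Alexander polynomials of four-manifolds that collapse with bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed orientable $4$-manifold with an infinite cyclic cover whose
first mod $2$ homology is finite. We prove that if $M$ collapses with bounded
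sectional curvature, then its Alexander polynomial is either cubic or reciprocal
modulo $2$. Conversely, every primitive polynomial that is reciprocal modulo $2$
and odd at $t=1$ occurs for a $4$-manifold of zero minimal volume. For homology
$S^1\times S^3$'s we obtain a further restriction on the roots. As an application,
we give one-relator groups that belong to no collapsing $4$-manifold, although
they are the fundamental groups of homology $S^1\times S^3$'s with positive scalar
curvature and zero minimal volume entropy.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

We say that a closed manifold $M$ \emph{collapses} if it carries metrics with
$|\sec|\le1$ whose injectivity radii tend to zero uniformly. By Cheeger--Gromov
\cite{CG1,CG2}, this happens exactly when $M$ has an F-structure of positive rank.
More precisely, there is $\epsilon(n)>0$ such that a metric with $|\sec|\le1$ and
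injectivity radius at most $\epsilon(n)$ at every point yields such a structure
\cite[Theorem 0.1]{CG2}. Hence an $n$-manifold that does not collapse has
\[
\MinVol(M):=\inf\{\operatorname{vol}(M,g):|\sec_g|\le1\}\ \ge\ v(n)>0 .
\]

The closed orientable $3$-manifolds that collapse are the graph manifolds. In
dimension four, Rong \cite{Ron} proved that a sufficiently small minimal volume is
zero, but no topological characterization of collapse is known. The standard lower
bounds for the minimal volume come from the Euler characteristic and the signature,
from the simplicial volume and the entropy \cite{Gro,PP}, and from Seiberg--Witten
theory \cite{LeB}. They give nothing for a homology $S^1\times S^3$ of positive
scalar curvature that bounds a $5$-dimensional handlebody with handles of index at
most two. Such manifolds arise from $2$-knots, and they are distinguished by their
Alexander polynomials. By Kinoshita \cite{Kin}, every integral polynomial with
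$\Delta(1)=\pm1$ occurs for a $2$-knot. This leads to the following part of the
classification problem.

\begin{problem}\label{problem}
Which polynomials are Alexander polynomials of collapsing $4$-manifolds? Does the
Alexander polynomial obstruct collapse when the invariants above vanish?
\end{problem}

Let $\phi:\pi_1(M)\to\Z$ be onto and let $\overline M$ be the associated infinite
cyclic cover. We call $\phi$ \emph{admissible} if $H_1(\overline M;\F)$ is finite.
This is automatic when $H^1(M;\F)=\F$. For admissible $\phi$, the space
$H_1(\overline M;\Q)$ is finite dimensional. The \emph{Alexander polynomial}
$\Delta_M\in\Z[t^{\pm1}]$ is the characteristic polynomial of the deck
transformation on this space, rescaled to be primitive. It is defined up to
$\pm t^j$, its degree is $\dim H_1(\overline M;\Q)$, and it depends only on
$(\pi_1(M),\phi)$. A primitive polynomial $\Delta$ is \emph{reciprocal modulo $2$} if
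\[
\Delta(t^{-1})\equiv t^j\Delta(t)\pmod 2\qquad\text{for some }j\in\Z .
\]

\begin{theorem}\label{thm-obstruction}
Let $M$ be a closed connected orientable $4$-manifold with an F-structure of
positive rank, and let $\phi$ be admissible. If $\deg\Delta_M\ne3$, then $\Delta_M$
is reciprocal modulo $2$.
\end{theorem}

The cubic case has to be excluded. The $T^3$-bundle over the circle whose monodromy
has characteristic polynomial $t^3-t-1$ collapses. The reduction modulo $2$ cannot
be avoided either, by the following converse.

\begin{theorem}\label{thm-realization}
Let $\Delta$ be primitive and reciprocal modulo $2$. There is a closed orientable
$4$-manifold $M$ with $\MinVol(M)=0$, and an admissible $\phi$, such that $\Delta_M$
is $\Delta$ or $(1+t)\Delta$. If $\Delta(1)$ is odd, we may take $\Delta_M=\Delta$.
\end{theorem}

Together these theorems settle Problem \ref{problem}, for admissible $\phi$, for all
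non-cubic polynomials with $\Delta(1)$ odd: \emph{such a polynomial occurs if and
only if it is reciprocal modulo $2$}. We do not determine which cubics occur, and
the full classification of collapsing $4$-manifolds is not attempted.

For manifolds obtained by surgery on $2$-knots there is a further restriction, which
is not a congruence.

\begin{theorem}\label{thm-homology}
In Theorem \ref{thm-obstruction}, assume that $H^1(M;\F)=\F$ and
$\deg\Delta_M\ge4$. Then the multiset of absolute values of the roots of $\Delta_M$
is invariant under $x\mapsto x^{-1}$. In particular, the first and last coefficients
of $\Delta_M$ agree up to sign.
\end{theorem}

The obstruction only involves the fundamental group, so it cannot be removed by
changing the smooth structure or the higher homotopy groups.

\begin{corollary}\label{cor-groups}
Let $\Delta=\sum_{i=0}^dc_it^i$ have degree $d\ge4$, with $c_0\ne0$ and
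$\Delta(1)=\pm1$. Assume that $\Delta$ is not reciprocal modulo $2$, and put
\[
G=\Big\langle\, x,y\ \Big|\ \prod_{i=0}^d x^iy^{c_i}x^{-i}\,\Big\rangle .
\]
\begin{enumerate}[\rm(1)]
\item $G$ is the fundamental group of a smooth homology $S^1\times S^3$ with positive
scalar curvature, zero simplicial volume and zero minimal volume entropy.
\item No closed smooth $4$-manifold with fundamental group $G$, orientable or not,
collapses. Each has minimal volume at least $v(4)$.
\end{enumerate}
\end{corollary}

An example is $\Delta=3t^4-3t+1$. In this case $H_1(G)=\Z$ and the commutator subgroup
of $G$ is not finitely generated, so none of these manifolds fibers over the circle.

The source of the symmetry is Milnor's duality theorem for the torsion of a
$3$-manifold \cite{Mil1}. Modulo $2$ this theorem needs no orientation. For
homeomorphisms of nonorientable surfaces, the resulting reciprocity modulo $2$ was
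used by Liechti--Strenner \cite{LS}. Theorem \ref{thm-realization} adapts Levine's
surgery construction of knot polynomials \cite{Lev}.

The main work is to extract $3$-manifolds from a mixed F-structure whose orbits may be
null-homotopic. The regions on which $\phi$ vanishes could a priori impose arbitrary
relations on the rest of $M$. We show that their vanishing Euler characteristic forces
them to act homologically as Dehn fillings.

The paper is organized as follows. In Section \ref{sec-decomposition} we cut $M$ into
pieces with pure structures. Section \ref{sec-reduction} expresses $\Delta_M$ in terms
of $3$-manifolds. Theorems \ref{thm-obstruction} and \ref{thm-homology} are proved in
Section \ref{sec-duality}, and Theorem \ref{thm-realization} and Corollary
\ref{cor-groups} in Section \ref{sec-examples}.

We use the following notation.

$\bullet$\quad If $Z$ is a space with a class $\phi\in H^1(Z;\Z)$ and $R$ is a
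$\Z[t^{\pm1}]$-algebra, $H_*(Z;R)$ is homology twisted by $g\mapsto t^{\phi(g)}$. A
connected $Z$ is \emph{null} if $\phi$ vanishes on $\pi_1(Z)$.

$\bullet$\quad $\Lambda$ is $\Q[t^{\pm1}]$ with all $t^m-1$, $m\ge1$, inverted. The
letter $k$ stands for either $\Q$ or $\F$. For admissible $\phi$ we have
$H_1(M;k(t))=0$ for both fields, since the rank of a matrix over $\Z[t^{\pm1}]$ can
only drop modulo $2$.

$\bullet$\quad If $H_1(Z;\Q(t))=0$, then $\Delta_Z$ is the primitive polynomial
generating the order of $H_1(Z;\Q[t^{\pm1}])$.

$\bullet$\quad $\Delta\sim\Delta'$ means equality up to $\pm t^j$ and cyclotomic
factors. The module $H_1(Z;\Lambda)$ determines $\Delta_Z$ up to $\sim$. Cyclotomic
polynomials are reciprocal up to sign, so $\sim$ preserves reciprocity modulo $2$.

\section{Decomposition of a collapsing four-manifold}\label{sec-decomposition}

\subsection{Pure structures}
A \emph{pure structure of rank $r$} is a locally constant sheaf of $r$-tori acting
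effectively, such that each orbit has a saturated neighborhood with a finite normal
cover on which the sheaf is constant and comes from a $T^r$-action. Invariant metrics,
invariant cut-off functions and slices exist, and the orbits are closed flat manifolds.

An F-structure of positive rank on a closed manifold has a finite \emph{regular atlas}
\cite[\S1]{CG1}. This is a cover by open sets $U_\alpha$ with pure structures such that
\begin{enumerate}[(a)]
\item at a point of $U_\alpha\cap U_\beta$, one of the two tori is contained in the other;
\item every point has an orbit of positive dimension in some $U_\alpha$.
\end{enumerate}
By (a), a set that is saturated for one chart is also saturated for the charts of
smaller rank.

\begin{lemma}\label{lem-abelian}
If a group $\pi$ has a normal abelian subgroup $N$ with $\phi(N)\neq0$, then
$H_*(\pi;\Lambda)=0$. In particular, a non-null annulus, M\"obius band or closed flat
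manifold is acyclic over $\Lambda$.
\end{lemma}

\begin{proof}
An element $z\in N$ with $\phi(z)=m\ne0$ is central in $N$, so $t^m-1$ annihilates
$H_*(N;\Lambda)$. Thus $H_*(N;\Lambda)=0$, and the Hochschild--Serre spectral sequence
applies.
\end{proof}

Let $P$ be a compact connected manifold with a pure structure of rank $r$ and saturated
boundary. Let $q:P\to O$ be the orbit map. The lattices of the tori form a local system
that maps to the fundamental groups of $P$. Its image is a normal abelian subgroup
$N\subset\pi_1(P)$, on which $\pi_1(P)$ acts through the monodromy in $GL_r(\Z)$.

By the slice theorem and van Kampen's theorem, $\pi_1(P)\to\pi_1(O)$ is onto, and its
kernel is normally generated by the fundamental groups of the orbits. These have finite
image in $\pi_1(P)/N$. So the kernel of $\pi_1(P)/N\to\pi_1(O)$ is generated by elements
of finite order, and an integral class that vanishes on $N$ is pulled back from $O$. The
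five-term sequence in group homology now gives the following.

\begin{lemma}\label{lem-pure}
If $\phi(N)\ne0$, then $H_1(P;\Lambda)=0$. If $\phi(N)=0$, there is an exact sequence
\begin{equation}\label{eq-five}
(N\otimes\Lambda)_{\pi_1(P)}\longrightarrow H_1(P;\Lambda)\longrightarrow
H_1(O;\Lambda)\longrightarrow0 .
\end{equation}
The same sequence holds with untwisted rational coefficients. If $r=1$ and $P$ is not
null, the first term of \eqref{eq-five} vanishes.
\end{lemma}

For the last assertion, an element with $\phi=m\ne0$ acts on $N$ by $\pm1$, and
$t^m\mp1$ is invertible in $\Lambda$.

\subsection{Pieces and walls}

\begin{proposition}\label{prop-pieces}
Let $M$ be a closed connected orientable $4$-manifold with an F-structure of positive
rank. Then $M$ can be cut along finitely many disjoint closed connected hypersurfaces,
the \emph{walls}, into compact connected \emph{pieces} with the following properties.
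\begin{enumerate}[\rm(1)]
\item Each piece $P$ has a pure structure without fixed points for which $\partial P$
is saturated, and $\chi(P)=0$.
\item In rank $1$ the orbit space $O$ is a $3$-manifold with
$\partial O=q(\partial P)$. In rank $2$ it is a surface with
$q(\partial P)\subset\partial O$. In rank $3$ it is an interval or a circle, and in rank
$4$ it is a point.
\item Each wall $Y$ has virtually polycyclic fundamental group and $b_1(Y;\Q)\le3$.
\item If a wall $Y$ is not null, then $H_0(Y;R)=H_1(Y;R)=0$ for $R=\Lambda$ and for
$R=k(t)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Delete from each chart the fixed points of its torus. By (b), the charts still cover
$M$. If a chart has rank $4$, then $M$ is a single orbit and there is nothing to cut.
Assume that all ranks are at most $3$. Choose compact saturated sets
$K_\alpha\subset U_\alpha$ whose interiors cover $M$. Let $W_r$ be the union of the
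interiors of those of rank $r$. By (a), $W_r$ has a pure structure of rank $r$.

\emph{Step 1. The pieces of rank $3$.}
Take an invariant function on $W_3$ with compact support that equals $1$ near
$M\setminus(W_1\cup W_2)$. Let $A_3$ be a superlevel set at a regular value in $(0,1)$,
and let $M'$ be the closure of $M\setminus A_3$. Each component $Y$ of $\partial A_3$ is
a $3$-dimensional orbit. It has a collar that is finitely covered by
$T^3\times(-\epsilon,\epsilon)$, where $T^3$ acts by translations.

On this cover, each chart $U_\alpha$ of rank at most $2$ determines a locally constant
subtorus of $T^3$. If a subtorus occurs at a point, then it occurs along its whole coset
through that point.

Suppose that a $2$-torus $H$ occurs on $T^3\times\{0\}$. If $H'\not\subset H$ is another
subtorus occurring there, then every coset of $H'$ meets every coset of $H$. At a point
of intersection (a) fails. Hence $H$ contains every subtorus of rank at most $2$ that
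occurs on $T^3\times\{0\}$, and in particular $H$ is invariant under the deck group. For
small $\epsilon$, a point of $K_\alpha$ in the collar is joined to $Y$ by a collar segment
inside $U_\alpha$. So $H$ contains the tori of all $K_\alpha$ of rank at most $2$
throughout the collar. We add the collar, with the action of $H$, to $W_2$.

If no $2$-torus occurs, then $Y$ is disjoint from all $K_\alpha$ of rank $2$. After this
modification, every component of $\partial M'$ is either contained in $W_2$ or disjoint
from its closure, and (a) still holds between $W_1$ and $W_2$.

\emph{Step 2. The pieces of rank $2$ and $1$.}
Take an invariant function on $W_2$ with compact support that equals $1$ near
$M'\setminus W_1$ and near $\partial M'\cap W_2$. Let $A_2$ be the intersection of $M'$
with a superlevel set at a regular value in $(0,1)$. The level set does not meet
$\partial M'$, so there are no corners. The closure $A_1$ of $M'\setminus A_2$ is a
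saturated subset of $W_1$. The pieces are the components of $A_1$, $A_2$ and $A_3$. The
two sides of a wall have different ranks, and the wall is saturated for both.

\emph{Step 3. The properties.}
A piece is stratified by bundles whose fibers are flat manifolds of positive dimension.
Its Euler characteristic is therefore zero, which proves (1).

In rank $1$, a neighborhood of an orbit is the mapping torus of an orthogonal map of
$\R^3$ of finite order. This map is a rotation, because $M$ is orientable. So its
quotient is homeomorphic to $\R^3$, or to a half-space at the boundary. In rank $2$, the
local orbit space is $\R^2$ modulo a finite orthogonal group, or $\R^3$ modulo a compact
group with identity component $SO(2)$, or half of one of these. The remaining ranks have
cohomogeneity at most one. This proves (2).

A wall $Y$ is orientable and has a pure structure of rank $2$ or $3$. So $Y$ is flat, or
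a torus bundle over the circle, or a union of two parts each of which is a solid torus or
a twisted interval bundle over the Klein bottle. In all cases $\pi_1(Y)$ is virtually
polycyclic of Hirsch length at most $3$. This proves (3).

Let $Y$ be non-null. The claim about $H_0$ is clear. The kernel of $\phi$ on $\pi_1(Y)$
is finitely generated, which gives $H_1(Y;k(t))=0$. If $Y$ is an orbit of rank $3$, Lemma
\ref{lem-abelian} gives $H_1(Y;\Lambda)=0$. Otherwise one side of $Y$ has rank $1$. By
Lemma \ref{lem-pure}, $H_1(Y;\Lambda)$ is then zero or equals $H_1(S;\Lambda)$, where $S$
is the orbit surface of $Y$. In the second case $S$ is non-null with virtually polycyclic
fundamental group. So $S$ is a torus or a Klein bottle, and Lemma \ref{lem-abelian}
applies again.
\end{proof}

\section{Reduction to three-manifolds}\label{sec-reduction}

In this section $M$ and $\phi$ are as in Theorem \ref{thm-obstruction}, and
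$\deg\Delta_M\ge4$.

\begin{proposition}\label{prop-reduction}
One of the following holds.
\begin{enumerate}[\rm(i)]
\item $\Delta_M\sim\det(t-A)$ for some $A\in GL_2(\Z)$.
\item $\Delta_M\sim\prod_v\Delta_{Q_v}$, where each $Q_v$ is a compact connected non-null
$3$-manifold, possibly nonorientable, whose boundary consists of tori and Klein bottles,
and $H_1(Q_v;\F(t))=0$. The product may be empty.
\end{enumerate}
\end{proposition}

By Proposition \ref{prop-pieces}, $\chi(M)=0$. We have $H_0(M;k(t))=H_1(M;k(t))=0$, and
duality gives the same in degrees $3$ and $4$. Hence
\begin{equation}\label{eq-acyclic}
H_*(M;k(t))=0\qquad\text{for }k=\Q\text{ and }k=\F .
\end{equation}

\subsection{The null pieces}

\begin{lemma}\label{lem-section}
The class $\phi$ is not dual to a connected hypersurface $Y$ with $b_1(Y;\Q)\le3$.
Consequently some piece is non-null, and no piece of rank $3$ is non-null with
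$\phi(N)=0$.
\end{lemma}

\begin{proof}
A lift of such a $Y$ would divide $\overline M$ into halves $M_+$ and $M_-$. The finite
dimensional space $H_1(\overline M;\Q)$ is carried by a compact set, which can be
translated into either half. So both halves surject onto $H_1(\overline M;\Q)$. By
Mayer--Vietoris, so does $Y$. This contradicts $\deg\Delta_M\ge4$.

If all pieces were null, $\phi$ would be pulled back from the dual graph $\Gamma$ of the
decomposition. Then $H_1(\Gamma;\Q(t))=0$, so $\Gamma$ has exactly one cycle, and $\phi$
is dual to a wall. If a non-null piece of rank $3$ had $\phi(N)=0$, its orbit space would
be a circle. The piece would then be all of $M$, and $\phi$ would be dual to a flat
$3$-dimensional orbit.
\end{proof}

\begin{lemma}\label{lem-caps}
No null wall lies between two non-null pieces. Each component $B$ of the union of the
null pieces is null, and its boundary is a single wall $Y$. Moreover, for $k=\Q$ and
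$k=\F$, the map $H_*(Y;k)\to H_*(B;k)$ is onto, and
\begin{equation}\label{eq-betti}
b_1(Y;k)=2\,b_1(B;k)-1 .
\end{equation}
\end{lemma}

\begin{proof}
For a connected space, $H_0(\,\cdot\,;\Q(t))$ is $\Q(t)$ if the space is null and is zero
otherwise. By \eqref{eq-acyclic} and Mayer--Vietoris, the map
\[
\bigoplus_{\text{null walls}}\Q(t)\longrightarrow\bigoplus_{\text{null pieces}}\Q(t)
\]
is an isomorphism. A null wall between two non-null pieces would lie in its kernel.

Suppose that $B$ consists of $p$ pieces and has $e$ interior walls and $e'$ boundary
walls. All these walls are null, so the isomorphism gives $e+e'=p$. We have $e\ge p-1$
since $B$ is connected, and $e'\ge1$ by Lemma \ref{lem-section}. So $e'=1$, and the dual
graph of $B$ is a tree. In particular $B$ is null.

Now apply Mayer--Vietoris to the splitting of $M$ along $Y$. By \eqref{eq-acyclic},
$H_*(Y;k(t))\to H_*(B;k(t))$ is onto. The coefficients are untwisted on $B$, so
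$H_*(Y;k)\to H_*(B;k)$ is onto. By Lefschetz duality there are exact sequences
\[
0\to H^{3-i}(B;k)\to H_i(Y;k)\to H_i(B;k)\to0 .
\]
Taking $i=0$ and $i=1$ gives $b_3(B)=0$ and $b_1(Y)=b_1(B)+b_2(B)$. Finally $\chi(B)=0$
gives $b_2(B)=b_1(B)-1$.
\end{proof}

For each non-null piece $P_v$, let $X_v$ be the union of $P_v$ with the components $B$
attached to it. Then $M$ is the union of the $X_v$ along the non-null walls. By
Proposition \ref{prop-pieces}(4),
\begin{equation}\label{eq-sum}
H_1(M;\Lambda)\cong\bigoplus_vH_1(X_v;\Lambda),\qquad H_1(X_v;k(t))=0 .
\end{equation}

Fix $v$ and drop it from the notation. Let $B_1,\dots,B_l$ be attached to $P$ along
$Y_1,\dots,Y_l$, and put
\[
L_i^k=\ker\big(H_1(Y_i;k)\to H_1(B_i;k)\big).
\]
By Lemma \ref{lem-caps} and Mayer--Vietoris, for every $k[t^{\pm1}]$-algebra $R$,
\begin{equation}\label{eq-quotient}
H_1(X;R)=H_1(P;R)\big/\big\langle L_1^k,\dots,L_l^k\big\rangle .
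\end{equation}
If $\phi(N)\neq0$, this vanishes for $R=\Lambda$ by Lemma \ref{lem-pure}. That covers rank
$4$ and, by Lemma \ref{lem-section}, rank $3$. It remains to study ranks $2$ and $1$ with
$\phi(N)=0$.

\subsection{Pieces of rank two}

\begin{lemma}\label{lem-rank2}
Let $P$ have rank $2$, with $\phi(N)=0$. Then $H_1(X;\Lambda)=0$, or else $X=M$ and
alternative {\rm(i)} of Proposition \ref{prop-reduction} holds.
\end{lemma}

\begin{proof}
Each $q(Y_i)$ is an arc or a circle in $\partial O$. Attach a disc to $O$ along every such
circle for which $q_*L_i^\Q\ne0$, and call the resulting surface $O'$. The class $\phi$
extends to $O'$. By \eqref{eq-five} and \eqref{eq-quotient}, the sequence
\[
(N\otimes\Lambda)_{\pi_1(P)}\to H_1(X;\Lambda)\to H_1(O';\Lambda)\to0
\]
is exact. By \eqref{eq-sum}, $H_1(O';\Q(t))=0$. Since $O'$ is non-null, this forces
$\chi(O')=0$. So $H_1(O';\Lambda)=0$ by Lemma \ref{lem-abelian}.

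If $X$ has a boundary wall $Y$, then $Y$ is saturated and non-null. The first map then
factors through $H_1(Y;\Lambda)=0$, so $H_1(X;\Lambda)=0$.

Otherwise $X=M$. As the $B_i$ are null, some $g\in\pi_1(P)$ has $\phi(g)=1$. Its monodromy
shows that $H_1(M;\Lambda)$ is a quotient of $\Lambda^2/(t-A)\Lambda^2$ for some
$A\in GL_2(\Z)$. A proper integral factor of $\det(t-A)$ is $1$ or $t\pm1$. So either
$H_1(M;\Lambda)=0$, or (i) holds.
\end{proof}

\subsection{Pieces of rank one}

\begin{lemma}\label{lem-rank1}
Let $P$ have rank $1$, with $\phi(N)=0$. By filling some null boundary components of $O$
one obtains a compact $3$-manifold $Q$, whose boundary consists of tori and Klein bottles,
with the following properties.
\begin{enumerate}[\rm(1)]
\item $H_1(X;\Lambda)\cong H_1(Q;\Lambda)$.
\item For every $\F[t^{\pm1}]$-algebra $R$, the map $H_1(P;R)\to H_1(Q;R)$ factors through
a surjection $H_1(X;R)\to H_1(Q;R)$.
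\end{enumerate}
\end{lemma}

\begin{proof}
The orbit surface of any wall of $P$ has virtually polycyclic fundamental group. So it is
$S^2$, $\R P^2$, a torus or a Klein bottle. For a non-null wall it is one of the last two.

Consider a null wall $Y=Y_i$. Write $B=B_i$, $L^k=L_i^k$ and $S=q(Y)$. If $S$ is
nonorientable, some loop in $Y$ reverses the circle orbit, because $Y$ is orientable.
Lemma \ref{lem-pure} with rational coefficients then gives $b_1(Y;\Q)=b_1(S;\Q)$. If $S$ is
a torus, it gives $b_1(Y;\Q)\in\{2,3\}$. Since $b_1(Y;\Q)$ is odd by \eqref{eq-betti}, we
conclude:
\begin{itemize}
\item $S$ is not $\R P^2$;
\item if $S$ is a Klein bottle, then $b_1(B;\Q)=1$ and the orbit is rationally trivial
in $Y$;
\item if $S$ is a torus, then $b_1(Y;\Q)=3$ and $b_1(B;\Q)=2$.
\end{itemize}

Let $E\subset H^1(B;\Z)$ consist of the classes that vanish on a circle orbit in $Y$. Their
restrictions to $Y$ are pulled back from $S$. Restriction to $Y$ is injective by Lemma
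\ref{lem-caps}, so we may regard $E$ as a subgroup of $H^1(S;\Z)$. By the list above,
$E\neq0$ unless $S$ is a sphere. We need two further facts.

First, $q_*L^\Q$ is the annihilator of $E$ in $H_1(S;\Q)$. Indeed, a rational class on $S$
vanishes on $q_*L^\Q$ exactly when its pullback to $Y$ extends over $B$.

Second, $E$ annihilates $q_*L^{\F}$, and $E/2E\to H^1(S;\F)$ is injective. The former holds
because the classes in $E$ extend over $B$. For the latter, $H^1(B;\Z)/E$ is torsion free,
so $E/2E$ injects into $H^1(B;\F)$. This in turn injects into $H^1(Y;\F)$ by Lemma
\ref{lem-caps}, and the composite factors through $H^1(S;\F)$.

We now choose the filling of $S$.
\begin{itemize}
\item If $S$ is a sphere, fill it with a ball.
\item If $E$ has rank one, it is generated by $ma$ with $a\in H^1(S;\Z)$ primitive. By the
second fact, $m$ is odd. Fill $S$ with the solid torus or solid Klein bottle whose
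projection to the core circle represents $a$ on $S$. Over either field, this kills exactly
the annihilator of $a$ in $H_1(S;k)$.
\item If $E$ has rank two, then $S$ is a torus and $q_*L^\Q=0=q_*L^{\F}$. Leave $S$
unfilled.
\end{itemize}
In each case, the part of $H_1(S;\Q)$ that is killed equals $q_*L^\Q$, and the part of
$H_1(S;\F)$ that is killed contains $q_*L^{\F}$. Extend $\phi$ by zero over the fillings.

The group $H_1(Q;R)$ is the quotient of $H_1(O;R)$ by the killed classes, as in
\eqref{eq-quotient}. Now (1) follows from \eqref{eq-quotient} and the isomorphism
$H_1(P;\Lambda)\cong H_1(O;\Lambda)$ of Lemma \ref{lem-pure}. Assertion (2) follows from
\eqref{eq-quotient} and the surjectivity of $\pi_1(P)\to\pi_1(O)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-reduction}]
Assume that (i) fails. By Lemma \ref{lem-rank2} and the discussion before it, only pieces
of rank $1$ with $\phi(N)=0$ contribute to the sum in \eqref{eq-sum}. For these take the
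manifolds $Q_v$ of Lemma \ref{lem-rank1}. Part (1) of that lemma gives
$\Delta_M\sim\prod_v\Delta_{Q_v}$. Part (2) and \eqref{eq-sum} give $H_1(Q_v;\F(t))=0$.
\end{proof}

\section{Duality and the obstructions}\label{sec-duality}

\subsection{Reciprocity modulo two}
For a finite complex $Z$ that is acyclic over $k(t)$, put
\[
\tau_k(Z)=\prod_i\big(\ord H_i(Z;k[t^{\pm1}])\big)^{(-1)^{i+1}} .
\]
We use the same notation for pairs. Up to a unit of $k[t^{\pm1}]$, this is the Reidemeister
torsion of the cellular chain complex over $k(t)$; see \cite{Mil2} or \cite[\S4]{Tur}. It is
multiplicative in the exact sequence of a pair.

\begin{lemma}\label{lem-duality}
Let $Q$ be a compact connected non-null $3$-manifold whose boundary consists of tori and
Klein bottles, with $H_1(Q;\F(t))=0$. Then every boundary component is non-null, and
$\Delta_Q$ is reciprocal modulo $2$.
\end{lemma}

\begin{proof}
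We have $\chi(Q)=0$, and the homology over $\F(t)$ vanishes in degrees $0$, $1$ and $3$. So
$Q$ is acyclic over $\F(t)$. By duality the same holds for $(Q,\partial Q)$, and hence for
$\partial Q$. Thus each boundary component $S$ is non-null.

If $\phi(\pi_1S)=m\Z$ with $m>0$, the infinite cyclic cover of $S$ consists of $m$ open
annuli that are permuted cyclically. Its $H_0$ and $H_1$ over $\F$ both have order $t^m-1$.
So $\tau_{\F}(\partial Q)=1$.

Duality and the universal coefficient theorem over $\F[t^{\pm1}]$ show that the order of
$H_i(Q,\partial Q)$ is obtained from the order of $H_{2-i}(Q)$ by $t\mapsto t^{-1}$.
Therefore, up to powers of $t$,
\begin{equation}\label{eq-mod2}
\tau_{\F}(Q)(t)=\tau_{\F}(Q,\partial Q)(t)=\tau_{\F}(Q)(t^{-1}).
\end{equation}

Let $\mathcal A$ be the localization of $\Z[t^{\pm1}]$ at the prime ideal $(2)$. It is a
discrete valuation ring with residue field $\F(t)$ and fraction field $\Q(t)$. By
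Nakayama's lemma the chain complex of $Q$ is acyclic over $\mathcal A$. Its torsion is a
unit $\tau\in\mathcal A$ that represents $\tau_\Q(Q)$ and reduces to $\tau_{\F}(Q)$. Write
\[
\tau=c\,t^j\,\frac{\Delta_Q}{D_0D_2},\qquad c\in\Q^\times,
\]
where $D_i$ is the primitive order of $H_i(Q;\Q[t^{\pm1}])$. The homology in degree $3$ is
both torsion and torsion free, so it does not contribute. Primitive polynomials are units
of $\mathcal A$, so $c$ is a unit at $2$. By \eqref{eq-mod2}, the reduction of
$\Delta_Q/(D_0D_2)$ is reciprocal.

It remains to see that $D_0$ and $D_2$ are products of cyclotomic polynomials. Let
$\phi(\pi_1Q)=m\Z$. Then $D_0=t^m-1$. By duality, $H_2(Q;\Q[t^{\pm1}])$ is, up to
$t\mapsto t^{-1}$, the module $\operatorname{Ext}^1$ of $H_0(Q,\partial Q)$ with
coefficients further twisted by the orientation character. It is therefore annihilated by
$t^{2m}-1$.
\end{proof}

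\begin{proof}[Proof of Theorem \ref{thm-obstruction}]
Up to a power of $t$, a primitive polynomial of degree at most $2$ reduces modulo $2$ to one
of $1$, $1+t$, $1+t^2$ and $1+t+t^2$. All of these are reciprocal. This proves the theorem
when $\deg\Delta_M\le2$, and also in case (i) of Proposition \ref{prop-reduction}. In case
(ii), apply Lemma \ref{lem-duality} to each $Q_v$.
\end{proof}

\subsection{Homology $S^1\times S^3$'s}

\begin{proof}[Proof of Theorem \ref{thm-homology}]
Put $R=\F[t^{\pm1}]$. Since $H^1(M;\F)=\F$, the Wang sequence shows that $t-1$ is surjective
on $H_1(M;R)$. This module is finitely generated over $R$. It is therefore finite, and $t-1$
is bijective on it and on all its submodules.

The conclusion holds for cyclotomic polynomials and for $\det(t-A)$ with $A\in GL_2(\Z)$. By
Proposition \ref{prop-reduction} it suffices to prove it for $\Delta_Q$, where $Q=Q_v$.

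We claim that the orientation character $w$ of $Q$ vanishes on the kernel of $\phi$. If not,
then
\[
H_1(Q;R)\longrightarrow H_1(Q;\F)\stackrel{w}{\longrightarrow}\F
\]
is a nonzero $R$-linear map, where $t$ acts trivially on $\F$. It vanishes on the image of
$H_1(\partial Q;R)$, because on a non-null torus or Klein bottle the kernel of $\phi$ consists
of orientation preserving loops.

By Lemma \ref{lem-rank1}(2), we obtain a nonzero map $H_1(X_v;R)\to\F$ that vanishes on the
images of the non-null walls. Extend it by zero on the other $X_{v'}$. It then descends to
\[
C=\operatorname{coker}\Big(\bigoplus_{Y\text{ non-null}}H_1(Y;R)\to
\bigoplus_{v'}H_1(X_{v'};R)\Big).
\]
By Mayer--Vietoris, $C$ is a submodule of $H_1(M;R)$. So $t-1$ is surjective on $C$, which
is a contradiction. The claim follows.

Let $\phi(\pi_1Q)=m\Z$. By the claim, $w(g)=\varepsilon^{\phi(g)/m}$ for a sign
$\varepsilon$. We have $\Delta_Q(t)=f(t^m)$, where $f(u)$ is the Alexander polynomial of $Q$
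for the class $\phi/m$. We now use this class, with $u$ in place of $t$. By Lemmas
\ref{lem-duality} and \ref{lem-abelian}, $\partial Q$ is acyclic over $\Lambda$. Hence
$H_1(Q;\Lambda)\cong H_1(Q,\partial Q;\Lambda)$. Duality and the universal coefficient
theorem identify the order of the right-hand side with $f(\varepsilon u^{-1})$. Thus
$f(u)\sim f(\varepsilon u^{-1})$, and the assertion about the absolute values of the roots
follows.

The product of these absolute values is then $1$, which gives the statement about the
coefficients.
\end{proof}

\section{Realization and examples}\label{sec-examples}

\subsection{Circle bundles over nonorientable three-manifolds}

\begin{proof}[Proof of Theorem \ref{thm-realization}]
Let $\Delta(t^{-1})\equiv t^j\Delta(t)$ modulo $2$. If $j$ is odd, the coefficients of the
reduction are equal in pairs, so $\Delta(1)$ is even. In this case replace $\Delta$ by
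$(1+t)\Delta$, which changes the parity of $j$. After multiplying by a power of $t$, we may
assume that $\Delta(t^{-1})\equiv\Delta(t)$ modulo $2$. Then $\Delta=a+b$, where
\[
a(t)=\tfrac12\big(\Delta(t)+\Delta(t^{-1})\big),\qquad
b(t)=\tfrac12\big(\Delta(t)-\Delta(t^{-1})\big)
\]
have integral coefficients.

Let $Q_0=\R P^2\times S^1$. Its fundamental group is $\Pi=\langle s\rangle\times\langle
t\rangle=\Z/2\times\Z$, its orientation character is given by $w(s)=-1$ and $w(t)=1$, and
its universal cover is $S^2\times\R$.

Let $K\subset Q_0$ be a framed null-homotopic knot. The first homology of the complement of
its preimage in $S^2\times\R$ is the free $\Z[\Pi]$-module on one meridian $\mu$. The framing
curve of the corresponding lift represents $\lambda\mu$, where $\lambda=\sum_gn_gg$ records
its linking numbers with the translates of that lift.

Start with an unknot in a ball. Push a finger of the knot around a loop representing
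$g\ne g^{-1}$, and clasp it with the knot. This changes $\lambda$ by $\pm(g+w(g)g^{-1})$, up
to a multiple of $1$, and either sign can be chosen. The coefficient $n_1$ can be prescribed
by changing the framing. Since $a$ is symmetric and $b$ is antisymmetric, we can arrange
\[
\lambda=a(t)+s\,b(t).
\]

Let $Q$ be the result of surgery on $K$. The homomorphism to $\Pi$ passes to $Q$ and is still
onto, and $w$ is still the orientation character. The $\Pi$-cover $\widetilde Q$ has
$H_1(\widetilde Q;\Z)=\Z[\Pi]/(\lambda)$. Let $\phi$ be the projection of $\Pi$ to $\Z$, so that
$\overline Q=\widetilde Q/\langle s\rangle$. Then
\[
H_1(\overline Q;\Q)=\Q[t^{\pm1}]/(a+b)=\Q[t^{\pm1}]/(\Delta).
\]
Modulo $2$ we have $\lambda^2=\Delta^2\ne0$. So $H_1(\widetilde Q;\F)$ is finite, and therefore
$H_1(\overline Q;\F)$ is finite.

Let $M$ be the unit circle bundle of $\det(TQ)\oplus\R$, and pull $\phi$ back to $M$. The
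manifold $M$ is orientable. The kernel of $H_1(\overline M;\Z)\to H_1(\overline Q;\Z)$ is
generated by the fiber. The fiber is reversed along an orientation reversing loop of
$\overline Q$, so its class has order at most $2$. Hence $\phi$ is admissible and
$\Delta_M=\Delta$.

The bundle is flat with structure group $\Z/2\subset O(2)$. So the local product metrics
$g_Q+\epsilon^2d\theta^2$ are globally defined. Their curvature does not depend on $\epsilon$,
and their volume tends to zero with $\epsilon$. Thus $\MinVol(M)=0$.
\end{proof}

\subsection{Groups that obstruct collapse}

\begin{proof}[Proof of Corollary \ref{cor-groups}]
Since $\Delta(1)=\pm1$, we have $H_1(G)=\Z$. Let $\phi(x)=1$ and $\phi(y)=0$. The
abelianization of $\ker\phi$ is $\Z[t^{\pm1}]/(\Delta)$. So $\phi$ is admissible, with Alexander
polynomial $\Delta$.

(1) Let $W$ be an orientable $5$-dimensional handlebody with one $0$-handle, two $1$-handles,
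and one $2$-handle attached along the relator. Put $M=\partial W$. Then $\pi_1(M)=G$. Since $W$
is a homology circle, $M$ is a homology $S^1\times S^3$.

The manifold $M$ is obtained from $S^4$ by surgeries of codimension at least $3$, so it has
positive scalar curvature \cite{GL}. Its classifying map factors through the $2$-complex
$W\simeq(\text{presentation complex})$, so its fundamental class vanishes in $H_4(G;\Z)$.
Hence its simplicial volume \cite{Gro} and its minimal volume entropy \cite{Bab} are zero.

(2) Let $M$ be any closed smooth $4$-manifold with $\pi_1(M)\cong G$. If $M$ is orientable,
Theorem \ref{thm-obstruction} shows that it has no F-structure of positive rank.

If $M$ is nonorientable, its orientation cover $M'$ corresponds to $\phi^{-1}(2\Z)$, because
$H^1(G;\F)=\F$. The class $\phi/2$ on $M'$ is admissible, since it has the same infinite cyclic
cover as $\phi$. Up to units, $\Delta_{M'}(t^2)=\Delta(t)\Delta(-t)$. Hence $\Delta_{M'}$ has
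degree $d$ and is congruent to $\Delta$ modulo $2$, up to a power of $t$. So $M'$ has no
F-structure of positive rank, and neither does $M$.

In both cases, \cite[Theorem 0.1]{CG2} shows that every metric on $M$ with $|\sec|\le1$ has a
point of injectivity radius greater than $\epsilon(4)$. So $M$ does not collapse, and
$\MinVol(M)\ge v(4)$.
\end{proof}

\end{document}
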